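\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{The Milnor-Thurston determinant and\\ truncated unitary matrices.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The zeros of the Milnor-Thurston determinant of an interval map are the
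reciprocals of the eigenvalues of its transfer operator outside the unit
disk. The smallest zero gives the entropy.

We find the asymptotic distribution of the others for Lebesgue almost every
mixing map with $d$ turning points which is a Collet-Eckmann polynomial of
degree $d+1$ or has constant slope. The number of eigenvalues of modulus
greater than $1+\eps$ is asymptotic to $d/(2\eps)$. For each such map, their
local statistics are those of a large Haar unitary matrix with $d$ rows and
columns removed. The result also holds for almost every non-hyperbolic real
quadratic polynomial. Along the way we show that the $d$ critical orbits are
jointly equidistributed for the product of the absolutely continuous
invariant measure.
\end{abstract}

\section{Introduction}

To a continuous interval map $f$ with $d$ turning points, Milnor and Thurston
\cite{MT} attached a matrix of power series recording the itineraries of these
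points. We use its $d\times d$ version $M(t)$ and put $D(t)=\det M(t)$.
Following work of Baladi, Keller and Ruelle \cite{BK,BR}, Rugh \cite{R}
identified the Milnor-Thurston determinant with a perturbation determinant for
the dual of the transfer operator
\[ \mathcal L\psi(y)=\sum_{f(z)=y}\psi(z), \]
acting on step functions of bounded variation. The peripheral eigenvalues of
$\mathcal L$, those with $|\lambda|>1$, are therefore the reciprocals of the
zeros of $D$ in the unit disk, with multiplicity. When $f$ has constant slope
$\pm s$, the numbers $\lambda/s$ are its Ruelle-Pollicott resonances.

One would like to know what this spectrum looks like. Its leading point is
$\exp(h_{\rm top})$, and it is finite for Markov maps. Thurston \cite{Th} and
Tiozzo \cite{Ti} studied the union of the spectra over all unimodal maps.
Individual non-leading eigenvalues of $\beta$-transformations were studied in
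\cite{FLP,Su}. These works do not describe the spectrum of one typical map.

In Rugh's formula the dual operator is a finite rank perturbation of a
contraction, a composition operator with weights $\pm1$. A random model of a
similar kind is a Haar unitary matrix with $d$ rows and columns removed
\cite{ZS}. As its size grows, its eigenvalues converge to a determinantal
process in the disk. Krishnapur \cite{K}, extending the case $d=1$ of Peres and
Vir\'ag \cite{PV}, proved that this process is the zero set of
$\det\sum_{n\geq0}G_nz^n$, where the $G_n$ are independent $d\times d$ matrices
of independent standard complex Gaussians. We denote by $\Pi_d$ its conformal
image in the upper half plane $\HH$. Its kernel with respect to area is
\[
 \frac d\pi\,\frac{(4\im\zeta\,\im\zeta')^{(d-1)/2}}
 {(i\overline{\zeta'}-i\zeta)^{d+1}},
\]
so its intensity is $d/(4\pi(\im\zeta)^2)$.

We show that this model is exact in the limit (Theorem \ref{thm main}).
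Consider mixing maps with $d$ turning points which are Collet-Eckmann
polynomials of degree $d+1$, or have constant slope. For almost every one of
them,
\begin{equation}\label{weyl}
 \#\{\lambda\in\operatorname{sp}\mathcal L:\ |\lambda|>1+\eps\}
 \sim\frac d{2\eps},\qquad \eps\to0 .
\end{equation}
Moreover, if the map is fixed and an angle $\theta$ is drawn uniformly, the
zeros of $\zeta\mapsto D(e^{i\theta+i\eps\zeta})$ converge in law to $\Pi_d$.
Thus the fine structure of the spectrum depends on the number of turning points
and on nothing else. For quadratic polynomials no hypothesis is left: almost
every one is hyperbolic, with finite peripheral spectrum, or obeys these laws
with $d=1$ (Example \ref{ex quadratic}).

For scalar series with independent coefficients, a Gaussian limit at the
boundary is in \cite{LMS} and zeros are counted in \cite{NNS}. The use of a
random angle goes back to Salem and Zygmund \cite{SZ}; see also \cite{AP}.
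Kneading coefficients are not independent, and their law under Lebesgue measure
on parameters is not stationary. Our main input about this law is that the
parameters sharing $L$ kneading symbols with $f$ occupy a volume at most
\[ e^{o(L)}\prod_{j=1}^d|(f^L)'(fc_j)|^{-1} . \]
Ruelle's inequality then forces the critical orbits to be jointly
equidistributed (Theorem \ref{thm joint}). For one critical orbit,
equidistribution is due to Bruin \cite{Br} and Schnellmann \cite{Sc} in the
expanding case, and to Avila and Moreira \cite{AM2} in the quadratic case.
Entropy in parameter space appears in the complex setting in \cite{DGV}.

The volume bound also says that the kneading data cannot be compressed, and
this is enough for a Gaussian limit. That limit gives only the lower bound in
(\ref{weyl}), since many zeros could sit in a few clusters. To exclude clusters
we modify the critical itineraries one at a time and take a $d$-fold difference
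of the determinant. The difference is a product of polynomials with random
signs, and a cluster would make one of these sequences of signs predictable.

\section{Words of full entropy.}

Let $\A$ be a finite alphabet. For a shift invariant probability $\nu$ on
$\A^{\mathbb Z}$ we write $(X_n)$ for the coordinate process and $h(\nu)$ for its
entropy. We call $\nu$ a K-measure if the tail of the past is trivial. Products
of K-measures are K-measures. Lebesgue measure $d\theta$ on the circle is
normalized to have mass one.

\begin{definition}
Let $B_L\subset\A^L$, with $L$ running through an infinite set of integers. This
sequence is \emph{$\nu$-large} if $\log\#B_L\geq Lh(\nu)-o(L)$ and if, for every
block $b$ and $0<\alpha\leq1$, the frequency of $b$ among the first $\alpha L$
letters of $w$ tends to $\nu[b]$, uniformly in $w\in B_L$.
\end{definition}

For a K-measure the frequencies along each residue class modulo $T$ then also
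tend to $\nu[b]$. Indeed, their limits are invariant under the $T$-th power of
the shift and have average $\nu$, which is ergodic for this power.

Fix a finite Borel measure $m$ on the sequences $x=(x_n)_{n\geq1}$ in $\A$. Put
$x|L=x_1\ldots x_L$ and
\[ h_L(x)=-\frac1L\log m[x|L] . \]
We say that $x$ is \emph{$\nu$-typical} if its block frequencies converge to $\nu$
and $\liminf h_L(x)\geq h(\nu)$. The measure $\nu$ may depend on $x$.

\begin{lemma}\label{lem transfer}
Given sets $W_L\subset\A^L$, the following holds for $m$-almost every $x$.

(a) If the block frequencies of $x|L$ converge to $\nu$ along a subsequence, then
$\limsup h_L(x)\leq h(\nu)$ along that subsequence.

(b) If $x$ is $\nu$-typical and $x|L\in W_L$ infinitely often, then there is a
$\nu$-large sequence $B_L\subset W_L$.
\end{lemma}

Proof: Let $U$ be a condition confining finitely many block frequencies, on
initial segments of rational relative length, to rational open intervals. Let
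$W_L(U)$ be the set of words of $W_L$ satisfying $U$. Those with
$m[w]<L^{-2}/\#W_L(U)$ have total mass at most $L^{-2}$. There are countably
many $U$. By Borel-Cantelli, for almost every $x$, every $U$ and all large $L$,
\[ x|L\in W_L(U)\quad\Longrightarrow\quad \#W_L(U)\geq L^{-2}e^{Lh_L(x)} . \]
A diagonal choice of $U$ gives (b). For (a) take $W_L=\A^L$, and recall that at
most $e^{L(h(\nu)+\eps)}$ words have frequencies sufficiently close to $\nu$.
\qed\medskip

Let $\varphi$ be a real vector-valued function on $\A$. Under a K-measure $\nu$
the process $\varphi(X_n)$ has a spectral density matrix $\Sigma\in L^1$, with
Fourier series $\sum_ne^{in\theta}\operatorname{Cov}(\varphi(X_n),\varphi(X_0))$.
For a continuous complex vector function $g$ on $[0,1]$ and $w\in\A^L$ put
\[
 S_w(\theta)=\frac1{\sqrt L}\re\sum_{n=1}^Le^{in\theta}g(n/L)\cdot\varphi(w_n),
 \qquad V(\theta)=\frac12\int_0^1g(u)^{\sf T}\Sigma(\theta)\overline{g(u)}\,du .
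\]
The next proof adapts the martingale approximation of Peligrad and Wu \cite{PW},
who treat stationary processes; see also \cite{Bj}.

\begin{proposition}\label{prop clt}
For $m$-almost every $x$, if $x$ is $\nu$-typical for a K-measure $\nu$, then for
every $g$ the pair $(\theta,S_{x|L}(\theta))$ converges in law under $d\theta$ to
$(\theta,\sqrt{V(\theta)}Z)$, where $Z$ is an independent standard normal.
\end{proposition}

Proof: By Parseval's identity it suffices to treat a countable dense set of
polynomials $g$. Fix $l\in\mathbb Z$. We show that, for $Y$ uniform on a
$\nu$-large $B_L$,
\begin{equation}\label{clt}
 \int e^{il\theta}\big(e^{iS_Y(\theta)}-e^{-V(\theta)/2}\big)\,d\theta\to0
 \quad\mbox{in probability.}
\end{equation}
The proposition then follows from Lemma \ref{lem transfer}(b), applied to the
sets of words for which $\int e^{il\theta+iS_w(\theta)}d\theta$ lies in a given
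rational disk.

A constant $\varphi$ contributes $o(1)$ for $\theta\neq0$, so assume that
$\varphi$ has mean zero. For $0\leq j<r$ define
\[
 \beta_{j,n}=\E_\nu[\varphi(X_{n+j})|X_{[n-k,n]}]
 -\E_\nu[\varphi(X_{n+j})|X_{[n-k,n-1]}],
 \qquad\psi_n=\sum_{j<r}\beta_{j,n-j}.
\]
These are functions of finitely many letters, and the $\beta_{j,n}$ are uniformly
bounded. We take limits in the order $L$, $k$, $r$. By the K-property,
$\psi_0\to\varphi(X_0)$ in $L^2(\nu)$. Replacing $\varphi$ by $\psi$ therefore
changes $S_Y$ little in $L^2(d\theta)$, by Parseval and the frequency condition,
and changes $V$ little in $L^1$. The spectral density of $\psi$ is
$\E_\nu[\beta_\theta\beta_\theta^*]$, where
$\beta_\theta=\sum_je^{ij\theta}\beta_{j,0}$. Call $V_\psi$ the corresponding
variance.

Let $n$ be uniform in $(k,L]$. The law of $Y_{[n-k,n]}$ tends to that of
$X_{[-k,0]}$, so the conditional entropy $H(Y_n|Y_{[n-k,n-1]})$ tends to
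$h^{(k)}=H(X_0|X_{[-k,-1]})$. On the other hand
$H(Y_n|n,Y_{<n})\geq h(\nu)-o(1)$, by the chain rule and the size of $B_L$.
Pinsker's inequality gives
\[
 \frac1L\sum_n\E\big|\E[\beta_{j,n}(Y)|Y_{<n}]\big|^2
 \leq C(h^{(k)}-h(\nu))+o(1),
\]
and $h^{(k)}\to h(\nu)$. So, up to an error small in mean square, $S_Y(\theta)$ is
the sum of the martingale differences
\[
 \eta_n(\theta)=\frac1{\sqrt L}\re\sum_{j<r}e^{i(n+j)\theta}g(n/L)\cdot
 \big(\beta_{j,n}(Y)-\E[\beta_{j,n}(Y)|Y_{<n}]\big).
\]
Expand $\sum_n\eta_n(\theta)^2$ and $\sum_n\eta_n(\theta)\eta_n(\theta')$. The terms
containing $e^{\pm2in\theta}$ or $e^{\pm in(\theta\pm\theta')}$ tend to zero in mean
square, by Parseval. The remaining terms are evaluated by the frequency
condition. As $L$ and then $k$ tend to infinity, the two sums thus approach
$V_\psi(\theta)$ and $0$ in $L^1$.

For real martingale differences with $|\eta_n|\leq C/\sqrt L$ and a constant
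$v\geq0$ one has
\[
 \big|\E e^{i\sum\eta_n}-e^{-v/2}\big|
 \leq e^{C^2}\,\E\Big|\sum\eta_n^2-v\Big|+o(1).
\]
This follows as in \cite{Mc} from $\E\prod(1+i\eta_n)=1$ and
$e^{i\eta}=(1+i\eta)e^{-\eta^2/2+O(\eta^3)}$. We apply it to $\eta_n(\theta)$ and to
$\eta_n(\theta)-\eta_n(\theta')$, for which $C$ does not depend on $k$. It shows
that $\int e^{il\theta}(e^{i\sum\eta_n}-e^{-V_\psi/2})d\theta$ has small second
moment. This proves (\ref{clt}).
\qed

\section{A matrix-valued power series}

From now on $\A=A^d$, so a word $w$ consists of $d$ rows $w^1,\ldots,w^d$ over a
finite alphabet $A$. Fix $\phi:A\to\R^d$. For a finite or infinite word $u$ over
$A$ put $\Phi(u)=\sum_{n\geq1}t^n\phi(u_n)$. Let $M_w(t)$ be the matrix whose
$j$-th row is $e_j+\Phi(w^j)$, where $e_j$ is the $j$-th unit vector.

\begin{definition}
Two distinct words $u,u'\in A^\ell$ are \emph{exchangeable} for an invariant
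probability $\mu$ on $A^{\mathbb Z}$ if the laws of $(X_n)_{n\notin[1,\ell]}$ on the
events $X_{[1,\ell]}=u$ and $X_{[1,\ell]}=u'$ are not mutually singular. We call
$\mu$ \emph{admissible} if it is a K-measure and has exchangeable pairs
$u_j,u_j'\in A^\ell$, $1\leq j\leq d$, with
\[ \Delta(t):=\det\big(\Phi(u_j)-\Phi(u_j')\big)_{1\leq j\leq d}\not\equiv0 . \]
\end{definition}

For $N\geq1$ and $\zeta=\tau+iy\in\HH$ set
\[ F_w(\zeta)=N^{-d/2}\det M_w(e^{i\zeta/N}). \]
This function has period $2\pi N$. Hadamard's inequality and Parseval's identity
give
\begin{equation}\label{upper}
 \int_0^{2\pi N}|F_w(\tau+iy)|^{2/d}\,d\tau\leq CN(1+1/y).
\end{equation}

\subsection{Small values}

In this subsection $2\pi N$ is a power of two, $R=5000(d+1)$ and
$L=\lfloor RN\rfloor$. We start with a consequence of Szeg\H o's prediction
formula.

\begin{lemma}\label{lem signs}
Let $\xi(t)=\sum\xi_nt^n$ have $n_0$ non-zero coefficients at fixed places, given
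by independent fair signs. Let $\omega\geq0$ be a bounded function on the circle
with $\int\omega\,d\theta\geq\delta>0$. Then
\[
 \PP\Big(\int_{\omega>0}e^{2\omega}|\xi|^2d\theta\leq\delta n_0\Big)
 \leq e^{-c(\delta)n_0},\qquad c(\delta)=(1-e^{-\delta})^2/8 .
\]
\end{lemma}

Proof: Let $O$ be the outer function with $|O|=e^\omega$ on the circle and
$O(0)\geq e^\delta$. On the event in question, $\|O\xi\|_2^2\leq(1+\delta)n_0$. The
$n$-th coefficient of $O\xi$ is $O(0)(\xi_n+\gamma_n)$, where $\gamma_n$ depends
only on earlier signs. Summing over the $n_0$ places gives
$\sum|\xi_n+\gamma_n|^2\leq e^{-\delta}n_0$. This remains true when $\gamma_n$ is
replaced by the nearest point of $[-1,1]$. Then
$2\sum\xi_n\gamma_n\leq-(1-e^{-\delta})n_0$, and Azuma's inequality applies.
\qed\medskip

For a dyadic interval $Q\subset[0,2\pi N)$ with midpoint $\tau_Q$, let $U_Q$ be the
disk with center $\tau_Q+3i|Q|$ and radius $|Q|$. The \emph{weight} of a family
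$\Q$ of disjoint dyadic intervals is $\sum_{Q\in\Q}|Q|^2$. Let $W_L(\delta,q_0)$ be
the set of $w\in\A^L$ for which there is such a family, of weight between
$\delta N$ and $N$, with
\begin{equation}\label{small}
 |Q|\geq q_0\quad\mbox{and}\quad\sup_{U_Q}|F_w|\leq e^{-R|Q|/20}
 \quad\mbox{for all }Q\in\Q .
\end{equation}

\begin{proposition}\label{prop small}
Let $\mu$ be admissible and $\delta>0$. If $q_0$ is large enough, there is no
$\mu^{\otimes d}$-large sequence $B_L\subset W_L(\delta,q_0)$.
\end{proposition}

Proof: Suppose there is one. We choose a small $\eps$, then $T$, then $q_0$, and
finally let $N$ be large.

\emph{Independent choices.} Let $H_j$ be the entropy of $X_{[1,\ell]}$ under $\mu$,
conditioned on all other coordinates and on $X_{[1,\ell]}$ modulo the
identification of $u_j$ with $u_j'$. Exchangeability says that $H_j>0$. Choose $T$
so that these entropies increase by less than $\eps$ when, of the other
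coordinates, only the $T-\ell$ nearest on each side are given.

Consider the windows $rT+[1,\ell]$ for $1\leq r\leq n:=\lfloor N/T\rfloor$. Let
$\bar w$ be obtained from $w$ by identifying $u_j$ with $u_j'$ in row $j$ of every
window. We claim that
\[ \log\#\{\bar w:w\in B_L\}\leq Ld\,h(\mu)-n\sum_jH_j+o(N). \]
To see this, cut the words into blocks of length $kT$. Their empirical
distribution tends to the one given by $\mu^{\otimes d}$, both before and after
position $N$. By the chain rule, the identifications lower the entropy of a block
before position $N$ by at least $k\sum H_j$. Count the sequences of blocks with
these empirical distributions and let $k\to\infty$.

There are at most $2^{4\pi N/q_0}$ families $\Q$. For $q_0$ large we can therefore
find $B\subset B_L$ on which both $\bar w$ and $\Q$ are constant, with
$\log\#B\geq n(\sum H_j-\eps)$. On $B$, row $j$ of window $r$ takes at most two
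values. Let $h_{rj}$ be its entropy under the uniform measure on $B$. Grouping the
windows according to the neighboring part of $\bar w$, and using concavity of
entropy and the frequency condition, we get $\sum_rh_{rj}\leq n(H_j+\eps)$. Since
$\log\#B\leq\sum h_{rj}$, also $\sum_rh_{rj}\geq n(H_j-d\eps)\geq nH_j/2$.

Let $\PP$ be the law on words with the given $\bar w$ under which these binary
choices are independent, with the same marginals as on $B$. Jensen's inequality
gives
\[ \PP(B)\geq\#B\;e^{-\sum h_{rj}}\geq e^{-(d+1)\eps n}. \]
Draw $w,w'$ independently from $\PP$. Then
\[
 \Phi(w^j)-\Phi(w'^j)=\xi_j(t)\big(\Phi(u_j)-\Phi(u_j')\big),
 \qquad\xi_j(t)=\sum_r\xi_{rj}t^{rT},
\]
with independent symmetric $\xi_{rj}\in\{0,\pm1\}$. The probability that
$\xi_{rj}\neq0$ is at least $h_{rj}^2/2$. Put $\kappa=\min H_j^2/16$. By Hoeffding's
inequality, each $\xi_j$ has at least $\kappa n$ non-zero coefficients, except with
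probability $e^{-2\kappa^2n}$.

\emph{Differencing.} Form $2^d$ words by taking each row from $w$ or from $w'$. By
$d$ applications of Cauchy-Schwarz, as for box norms, they all lie in $B$ with
probability at least $\PP(B)^{2^d}$. Assume that they do. By multilinearity, the
alternating sum of their functions $F$ equals $p_0p_1\cdots p_d$, where
\[ p_0(\zeta)=\Delta(e^{i\zeta/N}),\qquad p_j(\zeta)=N^{-1/2}\xi_j(e^{i\zeta/N}). \]
Let $Q\in\Q$ and $q=|Q|$. By (\ref{small}) the product is at most $2^de^{-Rq/20}$ in
modulus on $U_Q$. So for some $j=j(Q)$ the mean of $\log|p_j|$ over $U_Q$ is at most
$-249q$.

We move this estimate to the real axis. Each $p_j$ is a polynomial of degree at
most $N$ in $e^{i\zeta/N}$, and
$\int_0^{2\pi N}|p_j(\tau+iy)|^2d\tau\leq CNe^{2|y|}$ for all real $y$. Disks of radius
$7q$ about the midpoints of intervals of length $q$ have bounded overlap. By the
sub-mean value inequality, at most $CNe^{-2q}$ intervals of length $q$ have
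$|p_j|>e^{8q}$ somewhere within distance $6q$ of $\tau_Q$, for some $j$. Discarding
them costs weight less than $\delta N/2$ when $q_0$ is large. If $Q$ remains and
$\tau\in Q$, the disk of radius $5q$ about $\tau$ contains $U_Q$, so
\[ \log|p_{j(Q)}(\tau)|\leq\tfrac{24}{25}\,8q-\tfrac1{25}\,249q\leq-q . \]

\emph{Conclusion.} Some value $j$ is shared by a subfamily $\Q'$ of weight at least
$\delta N/(2d+2)$. Define $\omega(\theta)=|Q|$ if $N\theta\in Q\in\Q'$, and
$\omega=0$ elsewhere. Then $\int\omega\,d\theta\geq\delta':=\delta/(4\pi(d+1))$. The
set $\{\omega>0\}$ has measure at most $1/q_0$, and on it
$|p_j(N\theta)|\leq e^{-\omega(\theta)}$.

For $j=0$ this is impossible when $q_0$ is large, because $\log|\Delta|$ is
integrable. For $j\geq1$ it gives
$\int_{\omega>0}e^{2\omega}|\xi_j|^2d\theta\leq N/q_0\leq\delta'\kappa n$. Apply Lemma
\ref{lem signs}, conditionally on the support of $\xi_j$, to each of the at most
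$2^{N/q_0}\leq e^{\eps n}$ subfamilies of the fixed family $\Q$. We obtain
\[
 e^{-2^d(d+1)\eps n}\leq d\,e^{-2\kappa^2n}+d\,e^{\eps n-c(\delta')\kappa n}.
\]
As $\kappa$ and $\delta'$ do not depend on $\eps$, this is a contradiction.
\qed\medskip

We now return to infinite sequences. With $\log^-=\max(0,-\log)$, put
\[ b_l=\log^-\max_{l\leq\tau\leq l+1}|F_x(\tau+i)|,\qquad 0\leq l<2\pi N . \]

\begin{proposition}\label{prop ui}
For $m$-almost every $x$, if $x$ is $\mu^{\otimes d}$-typical with $\mu$ admissible,
then
\[ \lim_{k\to\infty}\limsup_{N\to\infty}\frac1N\sum_{l:\,b_l\geq k}b_l=0 . \]
\end{proposition}

Proof: Suppose that the limit exceeds $4R\delta$, with $\delta<1/8$ a positive
rational. Let $q_0$ be a large integer and $k=4Rq_0^2$. For infinitely many $N$ we
can choose a function $\rho$, constant on each $[l,l+1)$ with value $0$ or a value in
$[k,b_l]$, such that $4R\delta N\leq\int_0^{2\pi N}\rho\leq RN$.

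Let $\Q$ consist of the maximal dyadic intervals with $\int_Q\rho\geq R|Q|^2$. They
cover $\{\rho>0\}$, and none is the whole of $[0,2\pi N)$. Maximality gives
$k\leq\int_Q\rho<4R|Q|^2$. So $|Q|\geq q_0$, and the weight of $\Q$ lies between
$\delta N$ and $N$.

Truncating one row at a time, write $F_x-F_{x|L}=e^{iL\zeta/N}\widetilde F$, where
$\widetilde F$ also satisfies (\ref{upper}). Let $\Psi$ be the Poisson extension of
$\log^+|F_x|+\log^+|\widetilde F|$ from the line $y=1$ to the half plane above it. On
each horizontal line $\int_0^{2\pi N}\Psi^2d\tau\leq CN$. By Harnack's inequality, at
most $CN/q^3$ intervals of length $q$ have $\sup_{U_Q}\Psi>q$. Discarding them costs
weight at most $CN/q_0<\delta N/2$.

Let $Q$ remain, and put $q=|Q|$. On the line $y=1$ we have
$\log|F_x|\leq\log^+|F_x|-\rho$. The Poisson kernel between $Q+i$ and $U_Q$ is at
least $1/(15q)$. So on $U_Q$ we have $\log|F_x|\leq q-Rq/15$ and
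$\log|\widetilde F|\leq q$, whence
\[ |F_{x|L}|\leq e^q(e^{-Rq/15}+e^{-Rq})\leq e^{-Rq/20}. \]
Thus $x|L\in W_L(\delta/2,q_0)$ infinitely often, for every large $q_0$. These sets
form a countable collection which does not depend on $\mu$. Lemma
\ref{lem transfer}(b) and Proposition \ref{prop small} exclude this for almost
every $x$.
\qed

\subsection{The distribution of zeros}

Zeros are counted with multiplicity, and $|\Gamma|$ is the normalized length of an
arc $\Gamma$.

\begin{theorem}\label{thm series}
For $m$-almost every $x$, if $x$ is $\mu^{\otimes d}$-typical with $\mu$ admissible,
then $D=\det M_x$ has the following properties, for every arc $\Gamma$, as the real
number $N$ tends to infinity.

(i) The number of zeros with $|t|<e^{-1/N}$ and $\arg t\in\Gamma$ is asymptotic to
$d\,|\Gamma|N/2$.

(ii) For $\theta$ uniform in $\Gamma$, the zeros of
$\zeta\mapsto D(e^{i\theta+i\zeta/N})$ in $\HH$ converge in law to $\Pi_d$.

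(iii) The integrals $\int\big|\log|N^{-d/2}D(e^{i\theta-1/N})|\big|\,d\theta$ stay
bounded.
\end{theorem}

Proof: Apply Proposition \ref{prop clt} with $\varphi(a^1,\ldots,a^d)=(\phi(a^j))_j$,
with $L=\lfloor R'N\rfloor$, and with $g$ a combination of exponentials
$u\mapsto e^{iR'u\zeta}$. By Parseval, the terms beyond $L$ are negligible as
$R'\to\infty$. The spectral density consists of $d$ equal diagonal blocks
$\Sigma_0(\theta)$. So, jointly with $\theta$,
\[
 N^{-1/2}M_x(e^{i\theta+i\zeta/N})\longrightarrow
 G(\zeta)\,\big(\Sigma_0(\theta)^{1/2}\big)^{\sf T}
\]
in finite dimensional distributions. Here $G$ is independent of $\theta$, and its
entries are independent Gaussian analytic functions with covariance
$i/(\zeta-\overline{\zeta'})$. Parseval's identity and Montel's theorem give
tightness, so the convergence holds in law for the topology of locally uniform
convergence. Comparing covariances, $G$ has the law of
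\[ \frac{\sqrt2}{\zeta+i}\sum_{n\geq0}G_n\Big(\frac{\zeta-i}{\zeta+i}\Big)^n . \]
By \cite{K}, the zeros of $\det G$ form the process $\Pi_d$. By Proposition
\ref{prop ui}, the determinant of the limit is almost surely not identically zero.
So $\det\Sigma_0\neq0$ almost everywhere, and Hurwitz's theorem gives (ii).

Next let $2\pi N$ be a power of two. Given a compact set $E\subset\HH$, take a disk
$\Omega$, relatively compact in $\HH$, containing $E$ and $[0,1]+i$. The function
$\log\sup_{l+\Omega}|F_x|-\log|F_x|$ is non-negative and superharmonic on $l+\Omega$.
At some point of $[l,l+1]+i$ it is at most
\[ b_l^*=b_l+\log^+\sup_{l+\Omega}|F_x| . \]
By the Poisson-Jensen formula, the number of zeros in $l+E$ is at most $Cb_l^*$, and
so is the integral of $\big|\log|F_x|\big|$ over any horizontal segment in $l+E$. For
$l$ uniform, the $b_l^*$ are uniformly integrable, by Proposition \ref{prop ui} and
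(\ref{upper}). A general $N$ differs from one of these values by a factor at most
two, which only changes $E$. This proves (iii). It also shows that in (ii) the
expected number of zeros in a box converges.

The box $[0,1)\times(1,2]$ contains on average $d/(8\pi)$ points of $\Pi_d$.
Integrating over $\theta$, the sector over $\Gamma$ contains $(d|\Gamma|/4+o(1))N$
zeros with $e^{-2/N}\leq|t|<e^{-1/N}$. Summing over $N,N/2,N/4,\ldots$ gives (i).
\qed

\section{The kneading matrix}

Let $\mathcal S_d$ be the space of continuous maps of $\R$ with $d$ turning points
and slopes $\pm s$, for some $s>1$. Let $\mathcal P_d$ be the space of real
polynomials of degree $d+1$ with $d$ distinct real critical points. Modulo
increasing affine conjugacy both are $d$-dimensional manifolds, and ``almost
every'' refers to Lebesgue measure on them.

Write $c_1<\cdots<c_d$ for the turning points and $v_j=f(c_j)$. We call $f$
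\emph{mixing} if they lie in the interior of a compact interval $I=f(I)$, and every
non-degenerate subinterval of $I$ is mapped onto $I$ by some iterate. A polynomial
is \emph{Collet-Eckmann} if $\liminf\frac1n\log|(f^n)'(v_j)|>0$ for every $j$.

Throughout this section $f$ is a mixing map in $\mathcal S_d$, or a mixing
Collet-Eckmann map in $\mathcal P_d$, restricted to $I$. We assume that the points
$f^n(c_j)$, $n\geq0$, are all distinct. This removes a null set, contained in
countably many proper algebraic sets. The endpoints of $I$ are among the $v_j$ and
$f(v_j)$, so $I$ then continues smoothly to an invariant interval for nearby maps.

Number the laps $0,\ldots,d$, and let $s_l=\pm1$ be the orientation of lap $l$. On
$I\times\{\pm1\}$ consider $\tilde f(z,\sigma)=(f(z),s_l\sigma)$, where $l$ is the lap
of $z$. The \emph{signed itinerary} of a point lists the laps and signs along its
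orbit, in the alphabet $A=\{0,\ldots,d\}\times\{\pm1\}$. Let $x=x(f)$ be the sequence
whose $j$-th row is the signed itinerary of $(v_j,s_j)$. Put
$\phi(l,\sigma)_k=\sigma$ for $k\leq l$ and $\phi(l,\sigma)_k=-\sigma$ for $k>l$.

Then $M=M_{x(f)}$ is the kneading matrix of \cite{R} with the boundary row and column
erased. This changes the determinant only by the factor $1-(s_0+s_d)t/2$
\cite[Appendix B]{RT}. By \cite[Theorem 3.1]{R}, the zeros of $D_f=\det M$ in the
unit disk are the reciprocals of the peripheral eigenvalues of $\mathcal L$, with
algebraic multiplicity.

\subsection{Signed itineraries}

For an $f$-invariant probability $\bar\mu$ let $\chi(\bar\mu)=\int\log|f'|\,d\bar\mu$.
We use two known facts.

First, $\chi(\bar\mu)>0$ for every $\bar\mu$. This is obvious in $\mathcal S_d$, and for
Collet-Eckmann polynomials it holds for all invariant measures on the Julia set
\cite{PRS}. In both cases $h(\bar\mu)\leq\chi(\bar\mu)$, by $h_{\rm top}=\log s$ or by
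Ruelle's inequality.

Second, suppose that $\bar\mu$ is ergodic and $h(\bar\mu)=\chi(\bar\mu)>0$. By Dobbs's
extension of a theorem of Ledrappier \cite[Section 1.2]{D}, $\bar\mu$ is absolutely
continuous, with density bounded below on some interval. Moreover it is generated
by an expanding induced Markov map on an open interval $J$, with full diffeomorphic
branches, bounded distortion and integrable return time.

\begin{lemma}\label{lem admissible}
There is at most one ergodic $\bar\mu$ with $h(\bar\mu)=\chi(\bar\mu)$. Let $\mu$ be the
two-sided extension of the law of the signed itinerary of $(z,\sigma)$, where $z$
has law $\bar\mu$ and $\sigma$ is an independent fair sign. Then $\mu$ is admissible.
\end{lemma}

Proof: Since $f$ is mixing, $\bar\mu$ is equivalent to Lebesgue measure on $I$. This
gives uniqueness.

For the induced map, bounded distortion shows that the law of the present point,
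given any finite sequence of past branches, dominates a fixed multiple of Lebesgue
measure on $J$. The past branches and the present sign determine the past signed
itinerary. Hence
\begin{equation}\label{product}
 \mu\geq\mu^-\otimes\mu^+ ,
\end{equation}
where $\mu^-$ is a non-zero measure on pasts, and $\mu^+$ is the law of the signed
itinerary of $(z,+1)$ for $z$ uniform in $J$.

Let $U\subset I$ be an open interval. For large $\ell$ it contains two disjoint
intervals which $f^\ell$ maps onto $I$. Consecutive preimages of a non-critical
value have opposite orientations. So, up to a finite set,
\begin{equation}\label{cover}
 \tilde f^\ell(U\times\{+1\})=I\times\{\pm1\}\quad\mbox{for all large }\ell .
\end{equation}

The past and future tails of a stationary finite-valued process agree modulo null
sets, both being the Pinsker algebra. Represent a tail event by a Borel set
$E\subset I\times\{\pm1\}$. Then $\tilde f^{-\ell}E$ agrees $\mu$-almost everywhere with
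an event of the past. By (\ref{product}) and Fubini, it is null or conull in
$J\times\{+1\}$. By (\ref{cover}), $E$ is null or conull. So $\mu$ is a K-measure.

Fix $k$ and choose $z\in J$ with $f^n(z)=c_k$. No earlier iterate of $z$ is a turning
point. Small intervals $U,U'\subset J$ on the two sides of $z$ thus share $n$ letters
of their itinerary, and then lie in the two laps adjacent to $c_k$. By
(\ref{cover}), for large $\ell$ they contain subintervals which $f^\ell$ maps
increasingly onto a common interval $J'$. Let $u_k,u_k'\in A^\ell$ be their signed
itineraries, with initial sign $+1$. By (\ref{product}), the two laws in the
definition of exchangeability both dominate a multiple of
$\mu^-\otimes{\rm Leb}_{J'}$. So the words are exchangeable. Finally
\[ \Phi(u_k)-\Phi(u_k')=\pm2t^{n+1}\big(e_k+O(t)\big), \]
and taking the same $\ell$ for all $k$ we get $\Delta\not\equiv0$.
\qed

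\subsection{Volumes in parameter space}

Work in a small chart with parameter $a$. Let $m$ be the image under
$a\mapsto x(f_a)$ of Lebesgue measure on the parameters satisfying our standing
assumptions.

For polynomials we need the transversality theorem of Levin
\cite[Section 2.2]{Le}. It says that at a Collet-Eckmann parameter the linear forms
\[ \Lambda_j=\lim_{n\to\infty}\frac{\partial_a\,[f_a^n(v_j(a))]}{(f_a^n)'(v_j)},
 \qquad 1\leq j\leq d, \]
exist and are linearly independent.

\begin{lemma}\label{lem volume}
For almost every $f$,
\[ h_L(x(f))\geq\frac1L\sum_{j=1}^d\log|(f^L)'(v_j)|-o(1). \]
\end{lemma}

Proof: \emph{Constant slope.} On lap $l$ write $f(z)=s_ls\,(z-z_l)$. Place the origin so
that $z_0+z_d=0$, and put $\alpha_k=z_k-z_{k-1}$. Scaling so that $|\alpha|=1$, we may use
$(s,\alpha)$ as coordinates. We have
\[ z=\tfrac12\sum_k\alpha_k\operatorname{sgn}(z-c_k)+f(z)/f'(z),
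 \qquad s_jv_j/s=-\alpha_j/2 . \]
Iterating the first identity from $v_j$ gives $M(1/s)\alpha=0$. The number $1/s$ is the
smallest zero of $D_f$ \cite{MT}. It is simple, since the leading eigenvalue of a
mixing piecewise expanding map is simple \cite{HK,BK}. In particular the kernel of
$M(1/s)$ is a line.

If $(s',\alpha')$ has the same word $x|L$, the two kneading matrices differ by $O(t^L)$.
By Hurwitz's theorem $s'\to s$ uniformly as $L\to\infty$. Both $D_f(1/s')$ and
$M(1/s')\alpha'$ are $O(s'^{-L})$. Hence $|s'-s|$, and then $|\alpha'-\alpha|$, are
$O(s^{-L})$. So $m[x|L]=O(s^{-dL})$.

\emph{Polynomials.} Let $E$ be a set of parameters on which
$|(f^n)'(v_j)|\geq C^{-1}e^{\chi_0n}$, with fixed constants, and let $0<\eps<\chi_0/2$.
By countable covering it suffices to prove the estimate, up to an error $d\eps$, in a
neighborhood in $E$ of a given $a_0\in E$. Conjugate $f_a$ to $g_a$ by a smooth family
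of diffeomorphisms, equal to the identity at $a_0$, so that $I$ and the $c_j$ do not
move.

The map $f_{a_0}$ has negative Schwarzian derivative, so on each lap its difference
quotients dominate the geometric mean of the derivatives at the two points. The
ratios $g_a'/g_{a_0}'$ tend uniformly to $1$. For $a,a'$ near $a_0$ and $z,z'$ in the same
lap, it follows that
\begin{equation}\label{schwarz}
 \Big|\frac{g_a(z)-g_a(z')}{z-z'}\Big|\geq e^{-\eps}\,|g_a'(z)\,g_{a'}'(z')|^{1/2}.
\end{equation}

Let $a,a'\in E$ have the same word of length $L$. Fix $j$ and put $y_n=g_a^n(c_j)$,
$y_n'=g_{a'}^n(c_j)$. Then
\[ y_{n+1}-y_{n+1}'=\gamma_n(y_n-y_n')+V_n(a-a'), \]
where $\gamma_n$ is the difference quotient of $g_a$, and $V_n$ is the average of
$\partial_ag(y_n')$ on the segment from $a'$ to $a$. Since $y_0=y_0'$,
\[
 \frac{y_{L+1}-y'_{L+1}}{\gamma_1\cdots\gamma_L}
 =\sum_{n=0}^L\frac{V_n(a-a')}{\gamma_1\cdots\gamma_n}.
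\]
By (\ref{schwarz}) the denominators grow exponentially, uniformly on $E$. So the linear
form on the right tends to $\Lambda_j(a_0)$ as $a,a'\to a_0$ and $L\to\infty$. Use the
$\Lambda_j(a_0)$ as coordinates $a_j$, with the supremum norm.

Divide the parameters with a given word into $O(L^d)$ classes, according to the
integer parts $r_j$ of $\log|(g_a^L)'(g_ac_j)|$. In a small neighborhood and for large
$L$, two points of one class satisfy
\[ |a_j-a_j'|\leq\tfrac12\|a-a'\|+\delta_j,\qquad\delta_j=Ce^{\eps L-r_j}. \]
Order the indices so that $\delta_1\leq\cdots\leq\delta_d$. Two points of the class whose
coordinates beyond the $j$-th agree are within $2\delta_j$ of each other. By Fubini the
class has volume at most $C\prod\delta_j$.

The classes of volume less than $L^{-d-2}m[w]$, where $w$ is their word, have total
volume $O(L^{-2})$. Almost every $a$ eventually avoids them. Then
$m[x|L]\leq CL^{d+2}\prod\delta_j$, as required.
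\qed\medskip

Let $\mathcal C=\{c_1,\ldots,c_d\}$. To pass from derivatives to Lyapunov exponents we
need the following form of Tsujii's weak regularity \cite{Ts}.

\begin{lemma}\label{lem regular}
For almost every polynomial $f$ as above, the number
\[
 \vartheta(f)=\max_j\ \lim_{r\to0}\ \limsup_{L\to\infty}\frac1L\sum_{n=1}^L
 \log^+\frac r{\dist(f^nc_j,\mathcal C)}
\]
is zero.
\end{lemma}

Proof: Take a line $(f_u)$ through $f=f_0$ along which no $\Lambda_j$ vanishes. Gao and
Shen \cite[Reduced Main Theorem (i)]{GS} prove the following, after a smooth
normalization of the coordinates. There is $C$ such that, for every small $\eta$ and at
least half of the $u\in[-\eta,\eta]$, the sum of
$\log(\sqrt\eta/\dist(\cdot,\mathcal C))$ over the first $k$ returns of any critical
orbit to the $\sqrt\eta$-neighborhood of $\mathcal C$ is at most $Ck$, for all $k$.

The minimal time $T(\eta)$ between returns tends to infinity as $\eta\to0$, since no
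critical orbit of $f$ returns to $\mathcal C$. For these $u$ we have
$\vartheta(f_u)\leq C/T(\eta)$. Thus, for $\delta>0$, each point of the set
$\{\vartheta>\delta\}$ fails to be a density point of that set in almost every direction.
By Fubini and the density theorem on lines, the set is null.
\qed

\begin{theorem}\label{thm joint}
Almost every mixing map in $\mathcal S_d$, and almost every mixing Collet-Eckmann map in
$\mathcal P_d$, satisfies
\[ \frac1L\sum_{n=1}^L\delta_{(f^nc_1,\ldots,f^nc_d)}\longrightarrow\bar\mu^{\otimes d}, \]
where $\bar\mu$ is its absolutely continuous invariant probability. Moreover $x(f)$ is
$\mu^{\otimes d}$-typical, with $\mu$ as in Lemma \ref{lem admissible}.
\end{theorem}

Proof: Let $\nu$ be a limit of the block frequencies of $x(f)|L$ along a subsequence,
and let $\nu_j$ be the law of its $j$-th row. Since $f$ is mixing, a point is a
continuous and finite-to-one function of its itinerary. So $\nu_j$ projects to an
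$f$-invariant measure $\bar\nu_j$ of the same entropy. Along the subsequence,
$\frac1L\log|(f^L)'(v_j)|\to\chi(\bar\nu_j)$. This is trivial in $\mathcal S_d$ and follows
from Lemma \ref{lem regular} in $\mathcal P_d$. Lemmas \ref{lem volume} and
\ref{lem transfer}(a) now give
\[ \sum_j\chi(\bar\nu_j)\leq h(\nu)\leq\sum_jh(\bar\nu_j)\leq\sum_j\chi(\bar\nu_j). \]
So equality holds throughout. Almost every ergodic component of $\bar\nu_j$ then has
$h=\chi$, and $\bar\nu_j=\bar\mu$ by Lemma \ref{lem admissible}. The average of $\nu_j$ and
its image under reversal of signs is $\mu$. As $\mu$ is ergodic, $\nu_j=\mu$.

Let $X$ be one row and $Y$ the others. We have $h(X,Y)=h(X)+h(Y)$, so Pinsker's formula
gives $H(X_0|X_{<0},Y)=H(X_0|X_{<0})$. The law of $Y$ given $X_{\leq n}$ therefore does
not depend on $n$. Letting $n\to\pm\infty$ and using the K-property, we see that $Y$ is
independent of $X$. Thus $\nu=\mu^{\otimes d}$ for every subsequence. Finally, Lemma
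\ref{lem volume} gives $\liminf h_L\geq d\chi(\bar\mu)=dh(\mu)$.
\qed

\subsection{The peripheral spectrum}

Theorem \ref{thm joint} and Lemma \ref{lem admissible} verify the hypotheses of
Theorem \ref{thm series}. This proves our main result.

\begin{theorem}\label{thm main}
Let $d\geq1$. For almost every mixing Collet-Eckmann map $f\in\mathcal P_d$, and almost
every mixing map $f\in\mathcal S_d$, the determinant $D_f$ has properties (i)--(iii) of
Theorem \ref{thm series}. In particular, for every arc $\Gamma$, the eigenvalues of
$\mathcal L$ satisfy
\[
 \#\{\lambda:\ |\lambda|>1+\eps,\ \arg\lambda\in\Gamma\}\sim\frac{d\,|\Gamma|}{2\eps},
 \qquad\eps\to0 ,
\]
counted with algebraic multiplicity. For $\theta$ uniform in $\Gamma$, the point process
\[ \{\zeta\in\HH:\ e^{i\theta-i\eps\zeta}\in\operatorname{sp}\mathcal L\} \]
converges in law to $\Pi_d$.
\end{theorem}

These spectra are so dense that another map can hardly share one.

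\begin{corollary}
Let $f$ satisfy the conclusion of Theorem \ref{thm main}. Let $g$ be any continuous
piecewise monotone interval map with $d'\leq d$ turning points. Suppose that the
peripheral spectrum of $g$ contains that of $f$, with multiplicity, apart from a set
with $\sum(|\lambda|-1)<\infty$. Then $d'=d$ and $D_g/D_f$ is rational. In particular the
two peripheral spectra differ in only finitely many points.
\end{corollary}

Proof: The quotient $D_g/D_f$ has integer Taylor coefficients, and its poles satisfy
the Blaschke condition. The kneading matrix of $g$ has bounded coefficients, so
(\ref{upper}) applies to it with $d'$ in place of $d$. Together with (iii), this bounds
the mean of $\log^+|N^{(d-d')/2}D_g/D_f|$ on $|t|=e^{-1/N}$. Hence the quotient has
bounded Nevanlinna characteristic. By Cantor's theorem \cite{C}, such a function with
integer coefficients is rational. If $d'<d$, the means of $\log|D_g/D_f|$ would tend to
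$-\infty$, which is impossible for a non-zero rational function.
\qed

\begin{remarks}
Mixing maps contain a non-empty open subset of $\mathcal S_d$, adjacent to the map with
$d+1$ full branches. For them the theorem describes how the Ruelle-Pollicott resonances
accumulate on the circle of radius $1/s$. Collet-Eckmann maps have positive measure in
every $\mathcal P_d$ \cite{Ts,GS}. By \cite{GS}, that hypothesis may be replaced by
$\sum_n|(f^n)'(v_j)|^{-1}<\infty$ for all $j$. An exceptional set is unavoidable, because
Markov maps have finite peripheral spectrum. We have not treated non-constant weights,
nor non-mixing maps with $d\geq2$.
\end{remarks}

\begin{example}\label{ex quadratic}
Let $P(z)=z^2+c$. \emph{For almost every $c\in[-2,1/4]$, either $P$ is hyperbolic and its
peripheral spectrum is finite, or the conclusion of Theorem \ref{thm main} holds for $P$
with $d=1$.}

Indeed, here $D_P(t)=\sum_{n\geq0}t^n\operatorname{sgn}(P^n)'(c)$ when the critical point
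is not periodic. For hyperbolic $P$ the coefficients are eventually periodic, so $D_P$
is rational. By Lyubich \cite{Ly} and Avila and Moreira \cite{AM1}, almost every other
$P$ is finitely renormalizable and Collet-Eckmann. Apart from countably many $c$, its last
renormalization $f=P^p$ is unimodal and mixing on $I$, the interval with endpoints $f(0)$
and $f^2(0)$ \cite{MS}.

The proofs above use only the following facts about polynomials: negative Schwarzian
derivative, non-degenerate critical points, the Collet-Eckmann condition, positive
exponents, and independence of the $\Lambda_j$. All of them pass from $P$ to the family
$c\mapsto P^p|_I$; the form $\Lambda_1$ is multiplied by $(P^{p-1})'(c)\neq0$. So $D_f$
satisfies (i)--(iii). The intervals $P(I),\ldots,P^{p-1}(I)$ each lie on one side of $0$,
whence
\[ D_P(t)=D_f(t^p)\sum_{n=0}^{p-1}t^n\operatorname{sgn}(P^n)'(c). \]
A polynomial factor does not affect (i)--(iii). Neither does the substitution
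$t\mapsto t^p$, which replaces $(\theta,N)$ by $(p\theta,N/p)$ and covers each zero $p$
times. Whatever its entropy, $P$ thus has asymptotically $1/(2\eps)$ eigenvalues of
modulus greater than $1+\eps$, locally distributed as the Peres-Vir\'ag process.
\end{example}

\end{document}
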